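\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Morse theory, torsion and minimality of subspace and toric arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the complement of any arrangement of complex affine subspaces, or of translated subtori of a complex torus, has the homotopy type of a CW complex with the fewest cells that its integral homology allows. Thus it is minimal exactly when its homology is torsion-free, and every toric arrangement is minimal. The same cell count holds for real subspace arrangements under a transversality condition on the members of codimension two, and without any condition in dimension at most three. It fails for an arrangement of eleven planes in $\R^4$.
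\end{abstract}

\section{Introduction}

\footnotetext{2020 Mathematics Subject Classification. Primary 52C35, 32S22; Secondary 14N20, 55P15, 57M15.
\par Key words and phrases. subspace arrangement, toric arrangement, minimality, Morse theory}
Let $\A$ be a finite collection of affine subspaces of $\C^{\ell}$ or $\R^d$, or of translated subtori of $(\C^*)^{\ell}$. The members of $\A$ may have any dimensions. Let $M$ be the complement of their union. Write $b_k$ for the rank of $H_k(M;\Z)$ and $t_k$ for the least number of generators of its torsion subgroup. By the Smith normal form, a CW complex homotopy equivalent to $M$ has at least
\[
b_k+t_k+t_{k-1}
\]
cells of dimension $k$ \cite{Pitcher}. We call a space \emph{optimal} if it has the homotopy type of a CW complex attaining this bound for all $k$ at once. We call it \emph{minimal} if there is such a complex with just $b_k$ cells of dimension $k$. So minimal means optimal with torsion-free homology. (Unlike \cite{PS}, we put no condition on the cup product.)

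In this paper we prove that $M$ is optimal for every arrangement of complex subspaces and every arrangement of subtori (Corollary \ref{complex}). In particular all toric arrangements are minimal. A real arrangement has optimal complement if $d\leq3$, or if no member of codimension two cuts an intersection of members in a hyperplane of that intersection (Corollary \ref{real}). These are all cases of Theorem \ref{main}. It is then natural to ask whether every real arrangement is optimal. The answer is no in each dimension $d\geq4$, even when the homology is torsion-free (Theorem \ref{counter}).

A convex Morse function reduces the problem to one local pair of spaces for each intersection. We use a member of codimension two to express such a pair in terms of local pairs of smaller rank, and we repeat this until only cells and simply connected pairs are left. The homology of $M$ is the direct sum of the homology of these pieces. The resulting complex may still have too many cells, since $\Z/2\oplus\Z/3$ needs only one generator, and the last step is to cancel the surplus over the group ring of $\pi_1(M)$.

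Minimality of complex hyperplane arrangements is the theorem of Randell \cite{Randell} and of Dimca and Papadima \cite{DP}. Adiprasito \cite{Adi} extended it to $c$-arrangements, in which all members have real codimension $c$ and all intersections have codimension divisible by $c$. D'Antonio and Delucchi \cite{dAD} proved it for complexified toric arrangements, and Saini \cite{Saini} reduced toric arrangements of maximal rank to that case. Sugawara \cite{Sug} has shown that it holds for symplectic line arrangements and can fail for topological ones. The positive results in these papers concern members of a single codimension and complements with torsion-free homology. Arbitrary subspace arrangements can have torsion, by the formula of Goresky and MacPherson \cite{GM}, and the corresponding formula for subtori is due to Moci and Pagaria \cite{MP}. When $M$ is simply connected, optimality is classical \cite[Proposition 4C.1]{Hatcher}.

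The use of a convex function, and the fact that it is perfect on an affine arrangement, come from \cite[Part III]{GM}; see also \cite{CO}. We include a direct proof in the form we need. Singling out one member is the familiar idea of deconing, and the recursion it yields is parallel to the complementation formula of Bj\"orner and Walker \cite{BW}. Our passage from chain complexes to CW complexes is Wall's \cite{Wall}.

\section{Morse theory on the complement}

We work in $X=T\times\R^n$, where $T$ is a compact torus, possibly a point. A \emph{subspace} of $X$ is a set $Y=T_Y\times V_Y$, with $T_Y$ a coset of a closed connected subgroup of $T$ and $V_Y$ an affine subspace of $\R^n$. An \emph{arrangement} $\A$ is a finite set of subspaces of real codimension at least two, and $M=M(\A)$ is its complement. (Real hyperplanes are dealt with in Corollary \ref{real}.) The \emph{flats} are the connected components of the intersections of members, including $X$. They are subspaces, and are finite in number. We always assume that
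\begin{equation}\label{star}
V_Y\neq V_{Y'}\quad\text{for any flats } Y\subsetneq Y'.
\end{equation}
This is automatic when $T$ is a point.

Let $\B$ be a central arrangement, that is, an arrangement of linear subspaces of a vector space $E$. Its \emph{center} is its smallest flat, and its \emph{rank} is the codimension of the center. A linear form $\xi$ is \emph{generic} if it vanishes on the center and on no other flat. The associated \emph{local pair} is
\[
N(\B,\xi)=\bigl(M(\B),\,M(\B)\cap\{\xi<0\}\bigr).
\]
Its homotopy type does not change if we divide $E$ by a subspace of the center. For $\B$ empty it is $(E,\emptyset)$, which amounts to a $0$-cell. For a flat $Y$ of $\A$, we let $\A_Y$ be the central arrangement formed by the tangent spaces of the members containing $Y$.

Pairs of spaces are considered up to homotopy equivalence, and may be replaced by CW pairs. Homology has integer coefficients unless others are shown.

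\begin{definition}
A pair $(W,W')$ is \emph{assembled} from $(P_1,P_1'),\ldots,(P_r,P_r')$ if, up to homotopy equivalence relative to $W'$, the space $W$ is obtained from $W'$ by gluing on $P_1,\ldots,P_r$ in turn, each $P_i$ along a map from $P_i'$ to the space already built. It is \emph{perfectly assembled} if moreover $H_k(W,W')\cong\bigoplus_iH_k(P_i,P_i')$ for all $k$. A space $W$ is identified with the pair $(W,\emptyset)$.
\end{definition}

Perfect assembly is transitive, and it is preserved by taking the product of all the pairs with $(D^j,\partial D^j)$. By the K\"unneth formula, the product of a torus with $(P,P')$ is perfectly assembled from pairs $(P,P')\times(D^j,\partial D^j)$, one for each cell of the standard cell structure of the torus.

\begin{lemma}\label{convex}
Let $\A$ be an arrangement in $\R^n$, and let $U\subset U'$ be convex open sets which meet the same flats. Then $M\cap U\to M\cap U'$ is a homotopy equivalence.
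\end{lemma}

\begin{proof}
For each flat $Y$ meeting $U'$ choose $q_Y\in Y\cap U$, and let $O_Y$ be the set of points of $U'$ that lie only on members containing $Y$. These open sets cover $U'$. Take a subordinate partition of unity $\varphi_Y$ and consider the vector field $\sum\varphi_Y(x)q_Y-x$. If $x$ lies on a member $H$, only flats $Y\subset H$ contribute to the sum, so the field is tangent to $H$. At time $s\geq0$ the trajectory from $x$ lies in $e^{-s}x+(1-e^{-s})C$, where $C\subset U$ is the convex hull of the $q_Y$. Hence the forward flow exists for all time, preserves $U$, $U'$ and $M$, and carries every compact subset of $U'$ into $U$. So the inclusion is a weak equivalence of manifolds.
\end{proof}

Let $\Omega=\{\ell_1>0,\ldots,\ell_m>0\}\subset\R^n$ be a nonempty open polyhedron, where the $\ell_i$ are affine functions and $m=0$ is allowed. While $\Omega$ is fixed we ignore the flats with $V_Y\cap\Omega=\emptyset$. Let $f:\Omega\to\R$ be smooth with positive definite Hessian, and suppose that the sets $\{f\leq c\}$ are compact. Then $f$ has a single critical point $p_Y$ on $V_Y\cap\Omega$, its minimum. Put $c_Y=f(p_Y)$. We call $f$ a \emph{convex Morse function} if $p_Y\notin V_{Y'}$ whenever $V_{Y'}\subsetneq V_Y$.

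\begin{lemma}\label{exist}
For every affine function $\xi$ on $\R^n$ there are a convex Morse function $f$ on $\Omega$ and a number $b$ such that $\{f<b\}$ is contained in $\Omega\cap\{\xi<0\}$ and meets every $V_Y$ that meets $\Omega\cap\{\xi<0\}$.
\end{lemma}

\begin{proof}
Choose a point $q_Y\in V_Y\cap\Omega\cap\{\xi<0\}$ whenever there is one. Put $f_0(v)=|v|^2-\sum\log\ell_i(v)$, and let $b$ exceed all the numbers $f_0(q_Y)+|q_Y|+1$. Take $\kappa>0$ so large that $\kappa e^{\kappa\xi(q_Y)}<1$ for all $q_Y$ and $\kappa+\inf_\Omega(f_0(v)-|v|)>b$. Put $f_1=f_0+\kappa e^{\kappa\xi}$. For any linear form $\lambda$ of norm at most one, $f=f_1-\lambda$ has all the required properties except possibly the condition on the $p_Y$. Suppose that $p_Y\in V_{Y'}\subsetneq V_Y$. Then $\lambda$ agrees on the direction of $V_Y$ with the differential of $f_1$ at some point of $V_{Y'}\cap\Omega$. Since $\dim V_{Y'}<\dim V_Y$, this excludes only a set of $\lambda$ of measure zero.
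\end{proof}

Fix a convex Morse function $f$ and regard it as a function on $T\times\Omega$. Put $M_c=M\cap\{f<c\}$ for $-\infty\leq c\leq\infty$. Let $\xi_Y$ be the differential of $f$ at $p_Y$. It is generic for $\A_Y$. Indeed, if it vanished along a flat $Y'\supsetneq Y$ we would have $p_{Y'}=p_Y\in V_Y$, while $V_Y\subsetneq V_{Y'}$ by (\ref{star}).

\begin{proposition}\label{morse}
For $a<c$, the pair $(M_c,M_a)$ is perfectly assembled from the pairs $T_Y\times N(\A_Y,\xi_Y)$, where $Y$ runs over the flats with $a\leq c_Y<c$.
\end{proposition}

\begin{proof}
Since $M_a$ is empty for $a\leq c_X$, we may take $a$ finite.

\emph{Step 1: one critical level.} Let $b<c$, with no $c_Y$ strictly between them. In this step $Y$ denotes a flat with $c_Y=b$, if there is any. The torus $T_Y\times\{p_Y\}$ meets only members that contain $Y$. For otherwise it would meet a flat $Y'\subsetneq Y$, and then $p_Y\in V_{Y'}\subsetneq V_Y$ by (\ref{star}). In particular these tori are disjoint.

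Let $E$ be the sum of $\R^n$ and a complement to the direction of $T_Y$ in the Lie algebra of $T$. Translation identifies a neighborhood $B_Y$ of $T_Y\times\{p_Y\}$ with $T_Y\times\{e\in E:|e|<\rho\}$. We view $\A_Y$ as an arrangement in $E$, whose center is the direction of $V_Y$. Take $\rho$ so small that the closures of the $B_Y$ are disjoint, lie in $\{f<c\}$, and meet $\A$ in the product of $T_Y$ with $\A_Y$. On $B_Y$ the function $f$ is a convex function of $e$ alone. Put $O=\{f<b\}\cup\bigcup B_Y$. We claim that $M\cap O\to M_c$ is a homotopy equivalence.

For each $x\in\{f<c\}\setminus O$ we choose a translation-invariant vector field $u_x$, parallel to the smallest flat through $x$, with $df(u_x)<0$ at $x$. This is possible because $x$ is not a critical point of $f$ on that flat. If $x\in\partial B_Y$ we also arrange that $u_x$ points into $B_Y$, as follows. Let $e$ be the coordinate of $x$ and let $F$ be the smallest flat of $\A_Y$ through $e$. There is a point $q\in F$ with $|q|<\rho$ and $f(q)<f(e)$. If $F$ is the center, take $q=0$. If not, take a small $q$ with $\xi_Y(q)<0$, so that $f(q)<b$. By convexity, $u_x=q-e$ has both properties.

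Choose a neighborhood of $x$ which meets only members through $x$, on which $df(u_x)<0$, and in which $u_x$ points inward at all points of the $\partial B_Y$. Patch these fields, and the zero field on $O$, by a partition of unity. We obtain a field $u$ on $\{f<c\}$ which is tangent to all members and satisfies $df(u)\leq0$. At points outside $O$ it satisfies $df(u)<0$, and at those on $\partial B_Y$ it points strictly inward. The sublevel sets are compact, so the forward flow exists for all time. It preserves $M$ and $O$, and it carries each compact set into $O$. This proves the claim.

Now $M\cap O$ is the union of the open sets $M_b$ and $M\cap B_Y$. The convex set $\{|e|<\rho,\ f(e)<b\}$ lies in $\{\xi_Y<0\}$ and meets every flat of $\A_Y$ except the center. By Lemma \ref{convex},
\[
(M\cap B_Y,\,M_b\cap B_Y)\simeq T_Y\times N(\A_Y,\xi_Y).
\]
Thus $M_c$ is obtained from $M_b$ by gluing on these pairs simultaneously. Doing this level by level gives the assembly. It remains to show that it is perfect.

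\emph{Step 2: $T$ is a point.} Place the origin of $\A_Y$ at $p_Y$. If $c_Y\geq a$, then $\{f<a\}\subset\{\xi_Y<0\}$ by convexity, so inclusion induces a map
\[
\Phi_Y:H_*(M_c,M_a)\to H_*(N(\A_Y,\xi_Y)).
\]
We show that the $\Phi_Y$ with $a\leq c_Y<c$ together form an isomorphism onto the direct sum. Suppose first that no critical value lies strictly between $a$ and $c$. If $Y\neq Y'$ are both at level $a$, strict convexity gives $B_{Y'}\subset\{\xi_Y<0\}$ for small $\rho$. So $\Phi_Y$ is an isomorphism on the summand of Step 1 belonging to $Y$, and is zero on the others.

Otherwise let $b$ be the largest critical value below $c$, and use induction. The isomorphism for $(M_b,M_a)$ factors through $H_*(M_c,M_a)$. Hence the sequence
\begin{equation}\label{ses}
0\to H_*(M_b,M_a)\to H_*(M_c,M_a)\to H_*(M_c,M_b)\to0
\end{equation}
is exact. The $\Phi_Y$ with $c_Y=b$ factor through its last term, and the five lemma completes the induction. The same factorization now shows that (\ref{ses}) is split exact for all $a<b<c$.

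Apply this to a central arrangement $\B$, with $\Omega=E$, $a=-\infty$, $c=\infty$, and with $f$ and $b$ given by Lemma \ref{exist} for a generic $\xi$. Using Lemma \ref{convex} we find that
\begin{equation}\label{onto}
H_*(M(\B))\to H_*(N(\B,\xi))\quad\text{is split surjective.}
\end{equation}

\emph{Step 3: general $T$.} In the situation of Step 1, (\ref{onto}) and the K\"unneth formula show that $\bigoplus_YH_*(M\cap B_Y)\to H_*(M_c,M_b)$ is split surjective. This map factors through $H_*(M_c,M_a)$ for each $a<b$. So (\ref{ses}) is again split exact, and induction on the number of levels finishes the proof.
\end{proof}

We turn to the local pairs themselves.

\begin{definition}
An \emph{axis} of a central arrangement is a member $S$ of codimension two such that every flat is either contained in $S$ or transverse to $S$. An arrangement $\A$ is \emph{tame} if, for each flat $Y$ of codimension at least four, $\A_Y$ has an axis or has no member of codimension two.

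A pair $(P,P')$ is \emph{simple} if it is a cell $(D^k,\partial D^k)$, or if $P$ and $P'$ are both simply connected and $H_*(P,P')$ is finitely generated.
\end{definition}

If $\A$ is tame then so is each $\A_Y$. By van Kampen's theorem, the product of a simple pair with $(D^j,\partial D^j)$ is simple.

\begin{theorem}\label{local}
Let $\B$ be a tame central arrangement and let $\xi$ be generic. Then $N(\B,\xi)$ is perfectly assembled from simple pairs.
\end{theorem}

\begin{proof}
We use induction on the rank. We may assume that the center is $0$, and we write $M=M(\B)$. If $\B$ is empty, the pair is a $0$-cell. If $\B$ is nonempty and has no member of codimension two, both spaces are simply connected by general position. They are semialgebraic, so the pair is simple. Suppose that the rank is three and that $\B$ contains $m\geq1$ lines. Then the pair is equivalent to a two-sphere with $2m$ punctures, relative to a hemisphere with $m$ punctures, and it is perfectly assembled from $m-1$ one-cells.

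In all remaining cases there is an axis $S$. (In rank two it is the origin.) Write $S=\{x=y=0\}$ for linear forms $x,y$. A flat $Y$ not contained in $S$ is mapped onto $\R^2$ by $(x,y)$. Call it a \emph{complement} if $Y\cap S=0$, in which case $x,y$ are coordinates on $Y$. Every nonzero flat $Y$ which is not a complement meets $S$ in a nonzero flat, and $\xi$ does not vanish identically on $Y\cap S$.

Choose $x,y$ so that $x+y$ is not proportional to $\xi$ on any complement, and put $\xi'=\xi+\kappa(x+y)$. Take $\kappa>0$ so large that on each complement $\xi'$ is a combination of $x$ and $y$ with positive coefficients. The forms $\xi$ and $\xi'$ agree on $S$ and are independent on each complement. Hence $\{\xi<0\}\cap\{\xi'<0\}$ meets every nonzero flat. Two applications of Lemma \ref{convex} give $N(\B,\xi)\simeq(M,M^-)$, where $M^-=M\cap\{\xi'<0\}$.

Since $M$ misses $S$, it is covered by the four half-spaces
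\[
\{x>0\},\qquad\{y>0\},\qquad\{x<0\},\qquad\{y<0\}.
\]
Cyclically consecutive ones meet in the four quadrants, and there are no other overlaps. Let $U$ be one of these eight convex sets. It meets exactly the flats not contained in $S$. Among these, $U\cap\{\xi'<0\}$ meets every $Y$ which is not a complement, since we can lower $\xi'$ by moving along $Y\cap S$. By the choice of $\kappa$ it also meets every complement, unless $U$ is the quadrant
\[
\Omega=\{x>0,\ y>0\},
\]
in which case it meets none of them. By Lemma \ref{convex}, $M^-\cap U\to M\cap U$ is a homotopy equivalence for the seven sets $U\neq\Omega$.

The space $M$ is homotopy equivalent to its four parts in the half-spaces, joined by cylinders over its four parts in the quadrants. The same is true of $M^-$, compatibly with the inclusion \cite[Proposition 4G.2]{Hatcher}. Up to homotopy these two models differ only in the cylinder over $\Omega$. Therefore $M$ is obtained from $M^-$ by gluing on the single pair
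\[
(M\cap\Omega,\,M^-\cap\Omega)\times(D^1,\partial D^1).
\]
Apply Lemma \ref{exist} to $\Omega$ and $\xi'$. By Lemma \ref{convex} we have $(M\cap\Omega,M^-\cap\Omega)\simeq(M_\infty,M_b)$, and the flats with $c_Y\geq b$ are exactly the complements. Proposition \ref{morse} now shows that $N(\B,\xi)$ is perfectly assembled from the pairs
\[
N(\B_Y,\xi_Y)\times(D^1,\partial D^1),\qquad Y\text{ a complement}.
\]
Each $\B_Y$ is tame and has rank two less than $\B$, so the induction hypothesis applies.
\end{proof}

\noindent\textbf{Example } For $m$ complex lines through the origin of $\C^2$, any one of them is an axis and the other $m-1$ are the complements. The local pair of a single line is a $1$-cell, so the local pair at the origin consists of $m-1$ two-cells. Now consider the curves $z=1$, $w=1$ and $zw=2$ in $(\C^*)^2=(S^1)^2\times\R^2$. The flats are the whole torus, the three curves and three double points. Proposition \ref{morse} gives a complex whose cells are counted by $(1+t)^2+3t(1+t)+3t^2=1+5t+7t^2$, and these coefficients are the Betti numbers.

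\section{The number of cells}

We need a relative form of Wall's realization theorem \cite{Wall}, and we recall the argument. A tilde denotes the universal cover, and $C_*$ denotes cellular chains.

\begin{lemma}\label{wall}
Let $(W,K)$ be a pair of connected CW complexes such that $\pi_1(K)\to\pi_1(W)=\pi$ is an isomorphism. Let $D$ be a bounded complex of finitely generated free $\Z\pi$-modules, zero in degrees below two, which is chain homotopy equivalent to $C_*(\widetilde W,\widetilde K)$. Then $W$ is homotopy equivalent, relative to $K$, to a complex obtained from $K$ by attaching cells whose relative chain complex over $\Z\pi$ is $D$.
\end{lemma}

\begin{proof}
Let $g:D\to C_*(\widetilde W,\widetilde K)$ be an equivalence, and let $k\geq2$ be the lowest degree in which $D$ is nonzero. The relative Hurewicz theorem gives $\pi_k(W,K)\cong H_k(\widetilde W,\widetilde K)$. Use the images under $g$ of a basis of $D_k$ to attach $k$-cells to $K$. We get a complex $K'$ with the same fundamental group and a map $K'\to W$, which we turn into an inclusion. The map from $D_k=C_*(\widetilde K',\widetilde K)$ to $C_*(\widetilde W,\widetilde K)$ agrees with $g|D_k$ on homology. As $D_k$ is free, the two maps are chain homotopic. Passing to mapping cones gives an equivalence $D/D_k\to C_*(\widetilde W,\widetilde K')$, under which the connecting map to $D_k$ is induced by the differential of $D$. Repeat with $K'$ and $D/D_k$. When $D$ is exhausted, Whitehead's theorem applies.
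\end{proof}

\begin{proposition}\label{count}
A connected space which is perfectly assembled from simple pairs is optimal.
\end{proposition}

\begin{proof}
Let $(P,P')$ be a pair of simply connected spaces occurring in the assembly. Its homology vanishes below degree two. Write the homology as a sum of groups $\Z$ and $\Z/q$, with each $q$ a prime power. By Lemma \ref{wall} with $\pi$ trivial, we may assume that $P$ is obtained from $P'$ by attaching one \emph{free} $k$-cell for each summand $\Z$ in degree $k$, and two cells for each summand $\Z/q$ in degree $k$. These two are a \emph{generator} of dimension $k$ and a \emph{relator} of dimension $k+1$, whose boundary modulo $P'$ is $q$ times the generator. The pairs which are themselves cells also count as free cells.

Making the gluing maps cellular, we obtain a finite CW complex $W$. Since the assembly is perfect, $W$ has $b_k$ free $k$-cells, and its generators of dimension $k$ correspond to the prime-power cyclic summands of $H_k(W)$. There is only one $0$-cell, so every stage of the assembly is connected. Put $\pi=\pi_1(W)$.

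Let $K$ be the subcomplex formed by the free cells of dimension at most two. It contains the $1$-skeleton. A generator of dimension two is attached along a loop in a simply connected $P'$, so this loop is null-homotopic at the previous stage. By induction on the stages, $\pi_1(K)\to\pi$ is an isomorphism.

Each $P$ is simply connected, so its map to $W$ lifts to $\widetilde W$, and we use such lifts to choose a basis of $C=C_*(\widetilde W,\widetilde K)$. Fix $k\geq2$, and let $\Delta_k$ be the block of the differential going from the relators of dimension $k+1$ to the generators of dimension $k$. With the cells listed in order of attachment, $\Delta_k$ is a triangular matrix over $\Z\pi$. Its diagonal entries are the prime powers $q_1,\ldots,q_s$ occurring in $H_k(W)$. The largest number of them belonging to any one prime is $t_k$.

Suppose that two adjacent diagonal entries $q,q'$ of a triangular matrix are coprime integers, and let $z\in\Z\pi$ be the off-diagonal entry between them. Write $z=qz_1+z_2q'$. One row operation and one column operation remove $z$, without changing the diagonal or the triangular shape. Integer operations on these two rows and columns will then replace $(q,q')$ by $(q',q)$ or by $(1,qq')$, as we please, and the matrix remains triangular.

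Give $q_i$ the label $j$ if it is the $j$-th entry in the list belonging to its prime. Adjacent entries whose labels are in decreasing order belong to different primes, so we may sort the diagonal by label. The entries with a given label are then consecutive and pairwise coprime, and we merge them into one entry together with a string of ones. There are $t_k$ labels. So after a change of basis $\Delta_k$ is triangular with $s-t_k$ ones on the diagonal. The principal submatrix on these positions is invertible.

These changes of basis involve disjoint sets of cells for different $k$. Recall that an invertible block of the differential $C_{k+1}\to C_k$ can be cancelled by Gaussian elimination. The result is a chain homotopy equivalent complex without the basis elements of that block, in which the differentials in the other degrees are just the remaining submatrices. We may therefore cancel the invertible blocks for all $k$. We obtain a complex $D\simeq C$ of rank $t_2$ in degree two and of rank $b_k+t_k+t_{k-1}$ in each degree $k\geq3$. The complex $K$ has $b_k$ cells in each dimension $k\leq2$, and $t_0=t_1=0$. Lemma \ref{wall} now gives the required complex.
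\end{proof}

\begin{theorem}\label{main}
Let $\A$ be a tame arrangement in $T\times\R^n$ satisfying (\ref{star}). Then $M$ is optimal. So is $M\cap(T\times\Omega)$, for every nonempty open convex polyhedron $\Omega$.
\end{theorem}

\begin{proof}
The space $M\cap(T\times\Omega)$ is connected, since the members have codimension at least two. By Proposition \ref{morse} it is perfectly assembled from the pairs $T_Y\times N(\A_Y,\xi_Y)$. By Theorem \ref{local}, and the remarks on products, it is then perfectly assembled from simple pairs. Apply Proposition \ref{count}.
\end{proof}

\begin{corollary}\label{complex}
Let $M$ be the complement of finitely many translates of proper connected algebraic subgroups of $\C^r\times(\C^*)^s$, or of finitely many proper linear subspaces of $\C\mathbb{P}^r$. Then $M$ is optimal. In particular, $M$ is minimal if and only if $H_*(M;\Z)$ is torsion-free. If all the members are hypersurfaces, then $M$ is minimal.
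\end{corollary}

\begin{proof}
Write $\C^*=S^1\times\R$. A flat is the product of a complex affine subspace of some dimension $r'$ and a translated subtorus of some dimension $s'$. It is a subspace in our sense, with $\dim V_Y=2r'+s'$, so (\ref{star}) holds. All flats have even real dimension, so in each $\A_Y$ every member of real codimension two is an axis. Thus Theorem \ref{main} applies. If the members are hypersurfaces, the induction in Theorem \ref{local} passes only through complex hyperplane arrangements and ends with empty ones. All the simple pairs are then cells, and the homology is free.

In the projective case, if some member is a hyperplane we place it at infinity. If none is, $M$ is simply connected and Proposition \ref{count} applies to the pairs $(\mathrm{pt},\emptyset)$ and $(M,\mathrm{pt})$.
\end{proof}

For affine subspaces and for subtori, the groups $H_k(M)$ depend only on the poset of flats and their dimensions \cite{GM,MP}. The same is therefore true of the least possible number of $k$-cells. Theorem \ref{main} also applies to the non-compact abelian arrangements of \cite{BPP}, for the group $G=(S^1)^r\times\R^s$ with $s\geq1$ and $r+s\geq2$. Indeed each flat is a translate of a subgroup isomorphic to a power of $G$, which gives both (\ref{star}) and tameness.

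\begin{corollary}\label{real}
Let $\A$ be a finite set of proper affine subspaces of $\R^d$. Suppose that $d\leq3$, or that no member of codimension two meets a flat $Y$ in a hyperplane of $Y$. Then every connected component of $M$ is optimal.
\end{corollary}

\begin{proof}
The members of codimension at least two form a tame arrangement. Apply Theorem \ref{main} to it, taking for $\Omega$ each of the chambers cut out by the members of codimension one.
\end{proof}

This includes every real arrangement whose flats all have even codimension, and in particular the $2$-arrangements of \cite{Adi}.

\begin{corollary}\label{twisted}
Under the hypotheses of Theorem \ref{main}, let $\mathcal L$ be a local system of rank $r$ on $M$ over a field $\mathbb F$. Then $\dim H_k(M;\mathcal L)\leq r\dim H_k(M;\mathbb F)$ for all $k$.
\end{corollary}

\begin{proof}
The local system pulls back to a trivial one on each simple pair $(P_i,P_i')$ of the assembly. The long exact sequences give $\dim H_k(M;\mathcal L)\leq r\sum_i\dim H_k(P_i,P_i';\mathbb F)$. Since the assembly is perfect, the sum equals $\dim H_k(M;\mathbb F)$.
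\end{proof}

For complex hyperplane arrangements this inequality goes back to Cohen \cite{Cohen}, and it is sharpened in \cite{LMW}.

Finally we show that tameness cannot be omitted, already in the first dimension where it is a restriction. Give $\R^4=\R^2\times\C$ the coordinates $(x,y,w)$, and put $\zeta=\exp(2\pi i/3)$. For $j\in\Z/3$ and $\lambda\in\R$ define the planes
\[
L_j(\lambda)=\{w=\zeta^j(x+i\lambda y)\},\qquad
Z_j=\{x=0,\ \operatorname{Im}(\zeta^{-j}w)=\tfrac32y\}.
\]

\begin{theorem}\label{counter}
Let $\A$ consist of the nine planes $L_j(2)$, $L_j(4)$, $L_j(-3)$ and the two planes $Z_1$, $Z_2$. Then $M$ has torsion-free homology but is not minimal. Consequently, for every $d\geq4$ there is a central arrangement in $\R^d$ whose complement is connected and is not optimal.
\end{theorem}

\begin{proof}
We intersect with the unit sphere $S^3$ and keep the same names for the resulting great circles. Let $\Gamma$ be their union, and put $C_j=L_j(-3)$. Let $D_j$ be the union of the circles $L_j(\lambda)$ with $2\leq\lambda\leq4$. It lies in the great sphere where
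\[
h_j=\operatorname{Re}(\zeta^{-j}w)-x
\]
vanishes. It consists of two lunes, one with $y\geq0$ and one with $y\leq0$, joined at their two vertices on $y=0$. Its boundary is $\partial D_j=L_j(2)\cup L_j(4)$. We record the incidences.

(a) The $D_j$ are pairwise disjoint. For suppose that $\zeta^j(x+i\lambda y)=\zeta^k(x+i\lambda'y)$ with $j\neq k$ and $\lambda,\lambda'>0$. Comparing absolute values gives $\lambda y=\lambda'y$, and then $x=y=w=0$. For the same reason the $C_j$ are pairwise disjoint.

(b) The circle $C_k$ meets $D_k$ exactly in the two vertices. Parametrize each half of $C_k$ by $s=x/y$. On $C_k$ one computes
\[
h_{k+1}/y=-\tfrac32(s+\sqrt3),\qquad h_{k-1}/y=-\tfrac32(s-\sqrt3),
\]
and at the zero of $h_j$, for $j=k\pm1$, one has $w=\zeta^j(x+3iy)$. So as $s$ increases, $C_k$ crosses the interior of $D_{k+1}$ at $s=-\sqrt3$ and the interior of $D_{k-1}$ at $s=\sqrt3$. Both crossings are transverse, in the direction of decreasing $h_j/y$.

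(c) The circle $Z_m$ misses $C_m$, and meets each of the other two $C_k$ at $s=0$. It misses every $D_j$. For on $L_j(\lambda)\cap\{x=0\}$ the function $\operatorname{Im}(\zeta^{-m}w)$ equals $\lambda y$ or $-\lambda y/2$, and neither $\lambda$ nor $-\lambda/2$ equals $3/2$ when $2\leq\lambda\leq4$.

By (b) and (c) the graph $\Gamma$ is connected. By Alexander duality, $M\simeq S^3\setminus\Gamma$ has free homology, which vanishes above degree one. If $M$ were minimal it would have the homotopy type of a graph, and so would all its covers. We shall construct a cover with nonzero second homology.

Take four copies of $S^3\setminus(\Gamma\cup D_0\cup D_1\cup D_2)$, labelled by $\Z/3\cup\{*\}$. Glue them so that crossing $D_j$ in the direction of decreasing $h_j/y$ changes the label by the permutation
\[
g_j:\quad j-1\ \mapsto\ *\ \mapsto\ j+1\ \mapsto\ j-1,\qquad j\ \mapsto\ j.
\]
By (a) this defines a four-fold cover of $S^3\setminus\Gamma$. Each copy is connected: the $D_j$ have the homotopy type of circles and so do not separate $S^3$, and the rest of $\Gamma$ has codimension two. The $g_j$ generate a transitive group, so the cover is connected.

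Now label $\partial D_j$ by $j$. Label the arcs $|s|>\sqrt3$ of $C_k$ (including the points with $y=0$) by $k$. Label the arcs $|s|<\sqrt3$ of $C_k$, and the circles $Z_1$ and $Z_2$, by $*$. By (a), (b) and (c), circles which meet have the same label where they meet. Near $\partial D_j$ the sheet $j$ is well defined, because $g_j$ fixes $j$. At the crossings in (b) the labels change just as the sheets do, because $g_{k+1}(k)=*$ and $g_{k-1}(*)=k$. The labels therefore define a section of the cover over $R\setminus\Gamma$, where $R$ is a small closed regular neighborhood of $\Gamma$.

Let $W=S^3\setminus\operatorname{int}R\simeq M$, and let $\widehat W$ be the cover of $W$. It is a compact connected $3$-manifold. The image of the section over $\partial W$ is a nonempty union of components of $\partial\widehat W$, and it is not the whole of $\partial\widehat W$. With $\Z/2$ coefficients, the kernel of $H_2(\partial\widehat W)\to H_2(\widehat W)$ is generated by the class of the whole boundary. Hence $H_2(\widehat W;\Z/2)\neq0$, and $M$ is not minimal. For $d>4$, take the product with $\R^{d-4}$.
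\end{proof}

The permutation local system of this cover shows that Corollary \ref{twisted} fails for this arrangement as well. Each of the eleven planes meets another in a line, so there is no axis at the origin. We do not characterize the optimal arrangements among those which are not tame. Nor do we treat elliptic arrangements, for which (\ref{star}) fails.

\end{document}
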